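\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\APS}{\mathrm{AP}_{p,\mathrm{cb}}^{\mathrm{Schur}}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title[Noncommutative $L^p$-spaces of $\SL(n,\Z)$]{Approximation properties for noncommutative $L^p$-spaces of $\SL(n,\Z)$ and the Bochner--Riesz exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two complementary results on the noncommutative $L^p$-space of $\SL(n,\Z)$. The first is that for $n\geq 3$ and $|\frac1p-\frac12|>\frac{1}{2(n-1)}$, this Banach space fails Grothendieck's approximation property. So does the reduced $C^*$-algebra of $\SL(n,\Z)$.

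The second is that this range is optimal for $n=3$: for $\frac43\leq p\leq 4$, the space has the completely contractive approximation property. It follows that the von Neumann algebra of $\SL(3,\Z)$ is not isomorphic to that of $\PSL(n,\Z)$ for any $n\geq4$. Optimality of the range for $n\geq 4$ remains open.
\end{abstract}

\maketitle

\section{Introduction}
This article is about the values of $p$ for which the identity map of the noncommutative $L^p$-space of $\SL(n,\Z)$ can be approximated by maps of finite rank.

We write $L(\Gamma)$ for the von Neumann algebra of a countable group $\Gamma$ and $L^p(L(\Gamma))$ for its noncommutative $L^p$-space. We consider four properties of this space, each of which implies the next: the completely contractive approximation property (CCAP), the completely bounded approximation property (CBAP), the operator space approximation property (OAP), and Grothendieck's approximation property (AP). The last one only involves the Banach space structure. Definitions are given in Section \ref{sec=prelim}.

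Lafforgue and de la Salle \cite{LdlS} showed that $L^p(L(\SL(3,\Z)))$ fails the OAP for $p<\frac43$ and for $p>4$. De Laat and de la Salle \cite[Theorem 1.1]{dLdlS} obtained the failure of the CBAP and the OAP for $\SL(2n-3,\Z)$ when $p<2-\frac2n$ or $p>2+\frac{2}{n-2}$. This is still the range recorded in \cite{dlS}. Our first main result replaces $2n-3$ by $n$, and the operator space properties by the AP.

\begin{thm}\label{thm=noAP}
Let $n\geq3$ and $p\in[1,2-\frac2n)\cup(2+\frac{2}{n-2},\infty]$. Then the Banach space $L^p(L(\SL(n,\Z)))$ does not have the AP. Neither does $C^*_r(\SL(n,\Z))$.
\end{thm}

For a fixed group $\SL(n,\Z)$, the condition $|\frac1p-\frac12|>\frac{1}{2\lfloor(n+1)/2\rfloor}$ of \cite{dLdlS} thus becomes $|\frac1p-\frac12|>\frac{1}{2(n-1)}$. The exponent $2+\frac2{n-2}$ had appeared for $\SL(n,\R)$ in \cite{PRS}, for multipliers that depend only on the norm of a matrix. The question whether $C^*_r(\SL(3,\Z))$ has the AP is listed as open in \cite{dlS}.

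\begin{rem}
If $\Gamma$ contains every $\SL(n,\Z)$, then $L^p(L(\Gamma))$ fails the AP for all $p\neq2$. The existence of finite von Neumann algebras whose $L^p$-space fails the AP was known by an indirect argument, for $80<p<\infty$ from \cite{JNRX} and for all $1<p<\infty$, $p\neq 2$, from \cite{HX}.
\end{rem}

The proof of Theorem \ref{thm=noAP} is a trace argument in the manner of Enflo \cite{Enflo}. As in Lafforgue's work \cite{Lafforgue} and in \cite{LdlS,dLdlS}, local estimates are chained along a path to infinity. Instead of compact subgroups of the Lie group, we use averages over elementary subgroups of the lattice. This idea is due to Oppenheim \cite{Oppenheim} (see also \cite{dLdlS2}). There are two new points. Every local estimate takes place in a coset of an \emph{abelian} subgroup, which is why complete boundedness is not needed. Moreover, by enlarging a whole row of the matrix at a time, we can use a paraboloid with $n-2$ curved directions at every step, which gives the exponent. The proof also improves the result of \cite{dLdlS} on general lattices (Theorem \ref{thm=lattices}).

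\medskip
Our second main result goes in the opposite direction. It was asked in \cite{dLdlS} whether $L^p(L(\SL(3,\Z)))$ has the CBAP for some $p\neq2$. It does, for every $p$ that Theorem \ref{thm=noAP} does not exclude.

\begin{thm}\label{thm=CCAP}
Let $\Gamma$ be a discrete subgroup of $\SL(3,\C)$, and let $\frac43\leq p\leq4$. Then $L^p(L(\Gamma))$ has the CCAP. In particular, for $L^p(L(\SL(3,\Z)))$, each of the CCAP, CBAP, OAP and AP holds if and only if $\frac43\leq p\leq4$.
\end{thm}

The closest earlier result is due to Lai and Liu \cite{LL}. By a fourth moment argument, they proved that $\SL(3,F)$ has the Schur multiplier property $\APS$ for $\frac43\leq p\leq4$ and every local field $F$. For a lattice, this is a necessary condition for the CBAP. The version of \cite{LL} that we have seen leaves the CBAP open (Question 5.5 there). That preprint is also indexed under the title \emph{Completely contractive approximation on noncommutative $L^p$-spaces of $\SL_3$ lattices}, so another version of it may overlap with Theorem \ref{thm=CCAP}.

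We also work with fourth moments, but the argument is different. We show that the Fourier multipliers with symbols $(\frac13\Tr gg^*)^{-s}$, $s>0$, are complete contractions on $L^4(L(\Gamma))$. This comes from the Lorentzian signature behind Alexandrov's inequality for mixed discriminants \cite{Alexandrov}.

Together, the two theorems settle one case of the isomorphism problem for the factors $L(\PSL(n,\Z))$, which goes back to Connes \cite{Connes}. This way of attacking the problem is the one proposed in \cite{dLdlS}.

\begin{cor}\label{cor=noniso}
Let $n\geq4$ and $k\geq 1$. Then $L(\PSL(n,\Z))$ is not isomorphic to any von Neumann subalgebra of $M_k(\C)\otimes L(\SL(3,\Z))$. In particular, $L(\PSL(n,\Z))\not\cong L(\PSL(3,\Z))$.
\end{cor}

We do not know whether Theorem \ref{thm=noAP} is optimal for $n\geq4$.
\begin{center}
{\bf Question:} Does $L^p(L(\SL(n,\Z)))$ have the CBAP for $2<p\leq 2+\frac2{n-2}$?
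\end{center}
The number $2+\frac{2}{n-2}$ is the critical exponent of the Bochner--Riesz problem in $\R^{n-1}$, and a link with these exponents was conjectured by Parcet (see \cite{Parcet}). By \cite[Theorem 1.3]{dlS}, a positive answer for a single $p$ would imply a form of the Kakeya conjecture in dimension $\lfloor\frac{n+1}{2}\rfloor$. The expander problem studied in \cite{dLdlS} is not treated here; see \cite{Oppenheim,dLdlS2,Yao} for later progress on it.

Section \ref{sec=prelim} contains preliminaries, and Section \ref{sec=paraboloid} the local estimate. Theorem \ref{thm=noAP} is proved in Section \ref{sec=sln}. Section \ref{sec=sl3} contains the proofs of Theorem \ref{thm=CCAP}, which is independent of the previous two sections, and of Corollary \ref{cor=noniso}.

\section{Preliminaries}\label{sec=prelim}

\subsection{Noncommutative $L^p$-spaces}
Let $\Gamma$ be a countable group with left regular representation $\lambda$, and let $\tau$ be the canonical trace on $L(\Gamma)$. For $1\leq p<\infty$, the norm of $L^p(L(\Gamma))$ is $\|x\|_p=\tau(|x|^p)^{1/p}$, and the elements $\lambda(g)$ span a dense subspace. We put $L^\infty(L(\Gamma))=L(\Gamma)$ and write $p'$ for the conjugate exponent. By \cite{Pisier}, the completely bounded norm of a map $T$ on $L^p(L(\Gamma))$ is
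\[ \|T\|_{cb}=\sup_k\|\mathrm{id}\otimes T\|_{B(L^p(M_k(\C)\otimes L(\Gamma)))}. \]

We denote by $\C\Gamma$ the algebra of finitely supported functions on $\Gamma$ and identify $g\in\Gamma$ with the Dirac mass at $g$. Convolution is written as juxtaposition, and the pointwise product as $f_1\cdot f_2$. All probability measures are finitely supported. If $A<\Gamma$ is abelian and $f\in\C A$, then $\|\lambda(f)\|_p=\|\hat f\|_{L^p(\hat A)}$, where $\hat A$ carries the Haar probability measure.

\subsection{Approximation properties}\label{subsec=AP}
A Banach space $E$ has the AP if its identity is a limit of finite-rank maps, uniformly on compact sets. By Grothendieck's criterion \cite[Theorem 1.e.4]{LT}, $E$ fails the AP if some element of the projective tensor product $E^*\hat\otimes E$ has trace $1$ and induces the zero operator on $E$. The AP passes to complemented subspaces, to finite direct sums, and from $E^*$ to $E$.

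An operator space $E$ has the CBAP (resp.\ CCAP) if its identity is a pointwise limit of finite-rank maps $T_\alpha$ with $\sup_\alpha\|T_\alpha\|_{cb}<\infty$ (resp.\ $\leq1$). It has the OAP if there are finite-rank maps $T_\alpha$ such that $\mathrm{id}\otimes T_\alpha\to\mathrm{id}$ pointwise on $\mathcal K(\ell^2)\otimes_{\min}E$.

If $H<\Gamma$, then the conditional expectation makes $L^p(L(H))$ a complemented subspace of $L^p(L(\Gamma))$. If $H$ has finite index, the decomposition into cosets shows that $L^p(L(\Gamma))$ is isomorphic to a finite direct sum of copies of $L^p(L(H))$. Hence the AP of $L^p(L(\Gamma))$ passes to subgroups and is a commensurability invariant.

\subsection{The $\APS$}\label{subsec=schur}
This subsection is needed only for Theorem \ref{thm=lattices}. Let $1<p<\infty$. For a function $\varphi$ on a locally compact group $G$, let $\|\varphi\|_{cbM(S^p)}$ be the completely bounded norm of the Schur multiplier $(g,h)\mapsto\varphi(g^{-1}h)$ on the Schatten class $S^p(L^2(G))$. The group $G$ has the $\APS$ if some net in the Fourier algebra $A(G)\subset C_0(G)$ is bounded for this norm and tends to $1$ uniformly on compact sets.

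We use the following facts (see \cite[Section 2.3]{dLdlS}). The $\APS$ passes to closed subgroups \cite{LdlS}. It is invariant under local isomorphism of connected simple Lie groups with finite center \cite{deLaat}. If $\Gamma$ is a lattice in $G$ and $L^p(L(\Gamma))$ has the OAP, then $G$ has the $\APS$ \cite{LdlS}.

\subsection{Admissible seminorms}
\begin{dfn}\label{def=adm}
Let $2\leq p\leq\infty$. A seminorm $\|\cdot\|_*$ on $\C\Gamma$ is \emph{$p$-admissible} if
\begin{enumerate}
\item $\|gfh\|_*=\|f\|_*$ for all $g,h\in\Gamma$ and $f\in\C\Gamma$;
\item $\|f_1\cdot f_2\|_*\leq\|\hat f_1\|_{L^p(\hat A)}\|\hat f_2\|_{L^{p'}(\hat A)}$ for every abelian subgroup $A<\Gamma$ and all $f_1,f_2\in\C A$.
\end{enumerate}
\end{dfn}
Taking $A$ trivial, we see that $\|f\|_*\leq\|f\|_{\ell^1}$. Also, $\|\mu f\nu\|_*\leq\|f\|_*$ for all probability measures $\mu$ and $\nu$.

Let $E=L^p(L(\Gamma))$ if $1\leq p<\infty$, and $E=C^*_r(\Gamma)$ if $p=\infty$. Define $\theta_g\in E^*$ by $\theta_g(x)=\tau(\lambda(g)^{-1}x)$, and put
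\[ \Delta(f)=\sum_g f(g)\,\theta_g\otimes\lambda(g)\in E^*\otimes E,\qquad f\in\C\Gamma. \]

\begin{lemma}\label{lem=adm}
The seminorm $f\mapsto\|\Delta(f)\|_{E^*\hat\otimes E}$ is $\max(p,p')$-admissible. If $1<p<\infty$, then so is $f\mapsto\sup\{|\sum_gf(g)\varphi(g)| : \|\varphi\|_{cbM(S^p)}\leq1\}$.
\end{lemma}
\begin{proof}
The map $J(x)=\lambda(g)x\lambda(h)$ is a surjective isometry of $E$, and $\Delta(gfh)=((J^{-1})^*\otimes J)\Delta(f)$. This gives (1). For $f_1,f_2\in\C A$, orthogonality of characters gives
\[ \Delta(f_1\cdot f_2)=\int_{\hat A}\Big(\sum_{b}f_2(b)\overline{\chi(b)}\theta_b\Big)\otimes\Big(\sum_af_1(a)\chi(a)\lambda(a)\Big)\,d\chi. \]
For every $\chi$, the second factor has norm $\|\hat f_1\|_p$. By H\"older's inequality, the first has norm at most $\|\hat f_2\|_{p'}$. This proves (2), after exchanging $f_1$ and $f_2$ if $p<2$.

For the second seminorm, (1) holds because translating $\varphi$ only permutes the rows and columns of the Schur multiplier. The restriction of $\varphi$ to $A$ has $cbM(S^p)$-norm at most $1$. On an amenable discrete group, this norm equals the completely bounded norm of the Fourier multiplier \cite{NR}. Hence $\|\widehat{\varphi\cdot f_1}\|_p\leq\|\hat f_1\|_p$, and (2) follows from Parseval's identity and H\"older's inequality.
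\end{proof}

\section{Harmonic analysis on a discrete paraboloid}\label{sec=paraboloid}
Fix $n\geq3$ and $2+\frac2{n-2}<p\leq\infty$, and put $b=n-2$. In this section and the next, $C$ denotes a constant that depends only on $n$ and $p$. For an integer $K\geq1$, consider the function
\[ \omega_K=\tfrac1K1_{[0,K)}-\tfrac1{2K}1_{[0,2K)} \]
on $\Z$. It has $\ell^1$-norm $1$.

\begin{prop}\label{prop=paraboloid}
There exists $\eta\in(0,1]$, depending only on $n$ and $p$, with the following property. Let $N\geq2$ and $Q\geq1$ be integers, let $K=QN^3$, and let $\epsilon_1,\dots,\epsilon_b\in\{\pm1\}$. Define $f$ on $\Z^b\times\Z$ by
\begin{equation}\label{eq=f}
f(t,u)=N^{-2b}\,1_{[0,N^2)^b}(t)\;\omega_K\Big(u-Q\sum_j\epsilon_j\tbinom{t_j}{2}\Big).
\end{equation}
Then there is a finitely supported $h$ such that $f=f\cdot h$ and $\|\hat f\|_p\|\hat h\|_{p'}\leq CN^{-\eta}$.
\end{prop}
\begin{proof}
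The function $f$ is supported in the box $B=[0,N^2)^b\times[-nKN,nKN]$ of $\Z^{b+1}$, and $|B|\leq CN^{2b+1}K$. The function $h=|B|^{-1}1_{B-B}\ast1_B$ equals $1$ on $B$. By Plancherel and Cauchy--Schwarz, $\|\hat h\|_1\leq C$ and $\|\hat h\|_2\leq C|B|^{1/2}$. Hence, by H\"older's inequality,
\begin{equation}\label{eq=h}
\|\hat h\|_{p'}\leq C(N^{2b+1}K)^{1/p}.
\end{equation}

For $\xi\in[0,1]^b$ and $|\theta|\leq\frac12$, we have
\[ \hat f(\xi,\theta)=\hat\omega_K(\theta)\prod_jS(\xi_j,\epsilon_jQ\theta),\qquad S(\xi,\alpha)=N^{-2}\sum_{0\leq t<N^2}e^{2\pi i(\xi t+\alpha\binom t2)}. \]
Put $y=K|\theta|$. Then $|\hat\omega_K(\theta)|\leq C\min(y,y^{-1})$. Van der Corput's second derivative test \cite[Theorem 2.2]{GK} gives $|S(\xi,\alpha)|\leq C(|\alpha|^{1/2}+N^{-2}|\alpha|^{-1/2})$. Since $|Q\theta|=yN^{-3}$, it follows that
\begin{equation}\label{eq=vdc}
|S(\xi,\pm Q\theta)|\leq C(Ny)^{-1/2}\qquad\text{for }0<y\leq N.
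\end{equation}
Also, $|S|\leq1$ everywhere. These bounds give $\|\hat f\|_\infty\leq CN^{-1/2}$, which settles the case $p=\infty$.

Let $p<\infty$ and $\sigma=\min(2,\frac{b(p-2)}{2})$. The assumption on $p$ means that $\sigma>1$. By Plancherel, $\int_0^1|S(\xi,\alpha)|^2d\xi=N^{-2}$. Bounding the remaining powers of $|S|$ by \eqref{eq=vdc} if $y\leq N$ and by $1$ otherwise, we obtain
\begin{align*}
\|\hat f\|_p^p&\leq \frac{C}{N^{2b}K}\Big(\int_0^N\min(y,y^{-1})^p(Ny)^{-\sigma}dy+\int_N^\infty y^{-p}dy\Big)\\
&\leq\frac{C}{N^{2b}K}\big(N^{-\sigma}+N^{1-p}\big).
\end{align*}
Together with \eqref{eq=h}, this gives $(\|\hat f\|_p\|\hat h\|_{p'})^p\leq C(N^{1-\sigma}+N^{2-p})$.
\end{proof}

\subsection{Consequences for $\SL(n,\Z)$}
For $i\neq j$, let $e_{ij}(s)=1+sE_{ij}$ be the elementary matrix. For an integer $M\geq1$, define the probability measures
\[ X_{ij}(M)=\frac1M\sum_{0\leq s<M}e_{ij}(s),\qquad R_i(M)=\prod_{j\neq i}X_{ij}(M). \]
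The factors of $R_i(M)$ commute, and
\begin{equation}\label{eq=shift}
\|X_{ij}(M)e_{ij}(s)-X_{ij}(M)\|_{\ell^1}\leq 2|s|/M.
\end{equation}
We call a pair $(\mu,\nu)$ of probability measures on $\SL(n,\Z)$ \emph{$N$-stable} if, for all $j<k$ and $|s|\leq N^3$,
\[ \|\mu\, e_{jk}(s)-\mu\|_{\ell^1}\leq 2n/N\quad\text{and}\quad\|e_{kj}(s)\,\nu-\nu\|_{\ell^1}\leq 2n/N. \]
The next lemma says that a very long row can be inserted between two such measures at a small cost.

\begin{lemma}\label{lem=row}
Let $N\geq2$ and $M\geq N^3$ be powers of $2$, and let $(\mu,\nu)$ be $N$-stable. Then for every $i$ and every $p$-admissible seminorm,
\[ \|\mu R_i(M)\nu-\mu\nu\|_*\leq CN^{-\eta}\log M. \]
\end{lemma}
\begin{proof}
The factors of $R_i(N^3)$ with $j>i$ are almost absorbed by $\mu$, and those with $j<i$ by $\nu$. Hence $\|\mu R_i(N^3)\nu-\mu\nu\|_{\ell^1}\leq C/N$. We pass from $R_i(K)$ to $R_i(2K)$, for $K=N^3,2N^3,\dots,M/2$, by doubling one factor at a time. There are at most $C\log M$ steps. So it suffices to prove that
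\begin{equation}\label{eq=step}
\|\mu R_+\Omega R_-\nu\|_*\leq CN^{-\eta},
\end{equation}
where $k\neq i$, $K=QN^3$, $\Omega=X_{ik}(K)-X_{ik}(2K)$, and
\[ R_\pm=\prod_{j\in J_\pm}X_{ij}(K_j),\qquad K_j\in\{K,2K\}, \]
with $J_-=\{j\neq i: j<k\}$ and $J_+=\{j\neq i: j>k\}$. The set $J=J_-\cup J_+$ has $b$ elements.

For $t\in\Z$, put
\[ g_j(t)=e_{jk}(t)e_{ij}(Qt)\quad(j\in J_-),\qquad g_j(t)=e_{ij}(Qt)e_{jk}(t)\quad(j\in J_+). \]
Multiplying out the matrices shows that
\[ g_j(t)=g_j(1)^t\,e_{ik}\big(\pm Q\tbinom t2\big)\qquad\text{for }j\in J_\pm. \]
For distinct $j,j'\in J$, the subgroups $e_{ij}(\Z)$ and $e_{jk}(\Z)$ commute with $e_{ij'}(\Z)$ and $e_{j'k}(\Z)$. All of them commute with $e_{ik}(\Z)$. So the elements $g_j(1)$, $j\in J$, and $e_{ik}(1)$ form a basis of an abelian subgroup $A\cong\Z^b\times\Z$. Let
\[ \kappa=N^{-2b}\sum_{t\in[0,N^2)^J}\;\prod_{j\in J}g_j(t_j). \]
In this basis, $\kappa\Omega$ is the function \eqref{eq=f}. By Proposition \ref{prop=paraboloid} and admissibility,
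\begin{equation}\label{eq=kappa}
\|\mu R_+\kappa\Omega R_-\nu\|_*\leq\|\kappa\Omega\|_*\leq CN^{-\eta}.
\end{equation}

It remains to remove $\kappa$. Fix $t\in[0,N^2)^J$, and put $x_\pm=\prod_{j\in J_\pm}e_{ij}(Qt_j)$ and $y_\pm=\prod_{j\in J_\pm}e_{jk}(t_j)$. The commutation relations above give
\[ \mu R_+\Big(\prod_jg_j(t_j)\Big)\Omega R_-\nu=(\mu y_-)\,(R_+x_+)\,\Omega\,(x_-R_-)\,(y_+\nu). \]
The factors of $y_-$ are upper triangular, and those of $y_+$ are lower triangular. By stability, $\mu y_-$ and $y_+\nu$ are within $C/N$ of $\mu$ and $\nu$ in $\ell^1$. Since $Qt_j\leq K/N$, \eqref{eq=shift} shows that $R_+x_+$ and $x_-R_-$ are within $C/N$ of $R_+$ and $R_-$. Averaging over $t$, we get
\[ \|\mu R_+\kappa\Omega R_-\nu-\mu R_+\Omega R_-\nu\|_{\ell^1}\leq C/N. \]
This and \eqref{eq=kappa} prove \eqref{eq=step}.
\end{proof}

\section{Failure of the approximation property for $L^p(L(\SL(n,\Z)))$}\label{sec=sln}
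Theorem \ref{thm=noAP} will be deduced from the following statement.

\begin{thm}\label{thm=cauchy}
Let $n\geq3$. There are probability measures $m_r$, $r\geq 0$, on $\SL(n,\Z)$ such that $\|m_r\|_{\ell^\infty}\to0$ and
\[ \sum_r\|m_{r+1}-m_r\|_*<\infty \]
for every $p>2+\frac{2}{n-2}$ and every $p$-admissible seminorm.
\end{thm}

Let $d=\binom n2$. List the positions $(j,k)$ with $j<k$ in such a way that $k-j$ is non-increasing. For a tuple $\mathbf M=(M_1,\dots,M_d)$ of positive integers, write $M_{jk}=M_a$ if $(j,k)$ is the $a$-th position. Let $\mu_{\mathbf M}$ be the uniform probability measure on the upper unitriangular integer matrices $u$ with $0\leq u_{jk}<M_{jk}$ for all $j<k$. Let $\nu_{\mathbf M}$ be its image under transposition. We say that $\mathbf M$ is \emph{$N$-graded} if $M_d\geq N^4$ and $M_a\geq M_{a+1}^3$ for all $a<d$.

\begin{lemma}\label{lem=box}
Let $\mathbf M$ be $N$-graded, and let $j<k$.
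\begin{enumerate}
\item If $|s|\leq N^3$, then $\|\mu_{\mathbf M}\,e_{jk}(s)-\mu_{\mathbf M}\|_{\ell^1}\leq2n/N$.
\item Let $\mathbf M'$ be obtained from $\mathbf M$ by squaring $M_{jk}$. If $\mathbf M'$ is $N$-graded, then $\|\mu_{\mathbf M}X_{jk}(M_{jk}^2)-\mu_{\mathbf M'}\|_{\ell^1}\leq2n/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplying $u$ on the right by $e_{jk}(s)$ adds $s$ to $u_{jk}$, adds $su_{ij}$ to $u_{ik}$ for each $i<j$, and changes nothing else. In (2), we take $s$ uniformly distributed in $[0,M_{jk}^2)$.

For $i<j$, the position $(i,k)$ precedes both $(i,j)$ and $(j,k)$. So in both cases $|su_{ij}|\leq M_{ik}^{2/3}\leq M_{ik}/N$. Conditionally on $s$ and on the other entries, the entries $u_{ik}$, $i<j$, are independent and uniform. Omitting their translations therefore changes the distribution by at most $2(n-2)/N$ in $\ell^1$.

It remains to consider the entry $u_{jk}+s$. In (1), it is a uniform variable on $[0,M_{jk})$ translated by at most $M_{jk}/N$. In (2), it is a uniform variable on $[0,M_{jk}^2)$ translated by an independent amount at most $M_{jk}^2/N$. Either translation costs at most $2/N$.
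\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=cauchy}]
Let $N_r=2^{2^r}$, and define $\mathbf M^{(r)}$ by $M^{(r)}_a=N_r^{4\cdot3^{d-a}}$. Put
\[ m_r=\mu_{\mathbf M^{(r)}}\,\nu_{\mathbf M^{(r)}}. \]
Then $\|m_r\|_{\ell^\infty}\leq\|\mu_{\mathbf M^{(r)}}\|_{\ell^\infty}\to0$.

Fix $r$ and write $N=N_r$. We pass from $\mathbf M^{(r)}$ to $\mathbf M^{(r+1)}$ by squaring the coordinates one by one, in the order $a=1,\dots,d$. All intermediate tuples are $N$-graded. We do this first for $\mu$ and then for $\nu$, which takes $2d$ steps. By Lemma \ref{lem=box}(1) and its transpose, all pairs $(\mu,\nu)$ that occur are $N$-stable. Let $M=NM_1^{(r+1)}$. This is a power of $2$, and $\log M\leq C\log N$.

Consider a step that replaces $\mu$ by $\mu'$ by squaring $M_{jk}$. By \eqref{eq=shift}, we have $\|X_{jk}(M_{jk}^2)R_j(M)-R_j(M)\|_{\ell^1}\leq2/N$. With Lemma \ref{lem=box}(2), this gives
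\[ \|\mu'R_j(M)\nu-\mu R_j(M)\nu\|_{\ell^1}\leq C/N. \]
Applying Lemma \ref{lem=row} to $(\mu,\nu)$ and to $(\mu',\nu)$, we obtain
\[ \|\mu'\nu-\mu\nu\|_*\leq CN^{-\eta}\log N. \]
In a step that replaces $\nu$ by $\nu'$, the transpose of Lemma \ref{lem=box}(2) gives $\|X_{kj}(M_{jk}^2)\nu-\nu'\|_{\ell^1}\leq2n/N$. The same argument then applies with $R_k(M)$ in place of $R_j(M)$. Thus $\|m_{r+1}-m_r\|_*\leq CN_r^{-\eta}\log N_r$, which is summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=noAP}]
Let $E$ and $\Delta$ be as in Lemma \ref{lem=adm}, with $\Gamma=\SL(n,\Z)$. The assumption on $p$ says that $\max(p,p')>2+\frac2{n-2}$. By Theorem \ref{thm=cauchy}, the sequence $\Delta(m_r)$ converges in $E^*\hat\otimes E$ to some element $w$. Each $\Delta(m_r)$ has trace $\sum_gm_r(g)=1$, so $w$ has trace $1$.

The operator induced by $w$ sends $\lambda(g)$ to $\lim_rm_r(g)\lambda(g)=0$, so it vanishes on $E$. By Grothendieck's criterion, $E$ fails the AP. Finally, $L(\Gamma)$ fails the AP because its predual $L^1(L(\Gamma))$ does.
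\end{proof}

We now turn to general lattices. The hypothesis of the next theorem holds whenever $G$ has real rank at least $n$. Indeed, $G$ then contains a split simple subgroup of the same rank, and every irreducible root system of rank at least $n$ contains $A_{n-1}$. In \cite[Theorem 4.7]{dLdlS}, the rank had to be at least $\max(9,2n-3)$.

\begin{thm}\label{thm=lattices}
Let $n\geq3$, and let $\Gamma$ be a lattice in a connected simple real Lie group $G$ whose Lie algebra contains $\mathfrak{sl}(n,\R)$. If $p\in(1,2-\frac2n)\cup(2+\frac2{n-2},\infty)$, then $L^p(L(\Gamma))$ does not have the OAP.
\end{thm}
\begin{proof}
Let $\|\cdot\|_*$ be the second seminorm of Lemma \ref{lem=adm} on the group algebra of $\SL(n,\Z)$, and put $\varepsilon_r=\sum_{s\geq r}\|m_{s+1}-m_s\|_*$. By Theorem \ref{thm=cauchy}, $\varepsilon_r\to0$. If $\varphi\in c_0(\SL(n,\Z))$, then $\sum_gm_s(g)\varphi(g)\to0$ as $s\to\infty$. Hence
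\[ \Big|\sum_gm_r(g)\varphi(g)\Big|\leq\varepsilon_r\|\varphi\|_{cbM(S^p)}. \]
So no net in $c_0(\SL(n,\Z))$ that is bounded for this norm can converge pointwise to $1$. Therefore $\SL(n,\Z)$ fails the $\APS$, and so does $\SL(n,\R)$.

The subalgebra $\mathfrak{sl}(n,\R)$ integrates to a closed subgroup of $G$ with finite center (see the proofs of Lemma 4.6 and Theorem 4.7 in \cite{dLdlS}). The result now follows from the facts recalled in Section \ref{subsec=schur}.
\end{proof}

\section{Completely contractive approximation for $\SL(3,\Z)$}\label{sec=sl3}
Let $\Gamma$ be a discrete subgroup of $\SL(3,\C)$. For $g\in\SL(3,\C)$, put
\[ \psi(g)=\log\big(\tfrac13\Tr gg^*\big). \]
Since $\det gg^*=1$, the inequality of arithmetic and geometric means gives $\psi\geq0$. For $z\in\C$, let $T_z$ be the Fourier multiplier $\lambda(g)\mapsto e^{-z\psi(g)}\lambda(g)$, $g\in\Gamma$. Theorem \ref{thm=CCAP} will follow from the next result.

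\begin{thm}\label{thm=contraction}
If $|\operatorname{Im}z|\leq\frac13\operatorname{Re}z$ and $\frac43\leq p\leq4$, then $T_z$ is a complete contraction on $L^p(L(\Gamma))$.
\end{thm}

\subsection{Mixed discriminants}
Let $D$ be the symmetric real trilinear form on Hermitian $3\times3$ matrices such that $D(X,X,X)=\det X$. Replacing each argument $X$ by $gXg^*$ multiplies $D$ by $|\det g|^2$. Expanding $\det(t+X)$ gives
\begin{equation}\label{eq=D}
D(1,1,X)=\tfrac13\Tr X,\qquad D(1,X,Y)=\tfrac16\big(\Tr X\Tr Y-\Tr XY\big).
\end{equation}
In particular, $D$ is positive on triples of positive definite matrices. For $a,b,c\in\SL(3,\C)$, put
\[ [a,b,c]=\log D(aa^*,bb^*,cc^*). \]
This bracket is symmetric and invariant under simultaneous left translation. It satisfies $[a,a,b]=\psi(a^{-1}b)$, and in particular $[a,a,a]=0$.

A kernel $k$ is called positive definite if $\sum k(v,v')c_v\overline{c_{v'}}\geq0$ for all finitely supported families $(c_v)$. The following lemma is the classical positivity of Gromov products in real hyperbolic space (see \cite{FH}), applied to the form $D(aa^*,\cdot,\cdot)$.

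\begin{lemma}\label{lem=lorentz}
For all $a,b\in\SL(3,\C)$, the kernel
\[ G_{a,b}(v,v')=[a,b,v]+[a,b,v']-[a,v,v']-[a,b,b] \]
is positive definite on $\SL(3,\C)$.
\end{lemma}
\begin{proof}
By invariance, we may assume that $a=1$. By \eqref{eq=D}, the form $q=D(1,\cdot,\cdot)$ is negative definite on the hyperplane of traceless matrices, and $q(1,1)>0$. So $q$ has signature $(1,8)$. Let $B=bb^*$. As $q(B,B)>0$, the formula $\langle\xi,\xi'\rangle=-q(\xi,\xi')/q(B,B)$ defines an inner product on the $q$-orthogonal complement $B^\perp$.

For positive definite $V$, write $\frac{q(B,B)}{q(B,V)}V=B+\xi_V$ with $\xi_V\in B^\perp$. Then
\[ \frac{q(V,V')\,q(B,B)}{q(B,V)\,q(B,V')}=1-\langle\xi_V,\xi_{V'}\rangle. \]
Taking $V=V'$ shows that $\|\xi_V\|<1$. With $V=vv^*$ and $V'=v'v'^*$, we get
\[ G_{1,b}(v,v')=-\log\big(1-\langle\xi_V,\xi_{V'}\rangle\big)=\sum_{l\geq1}\frac1l\langle\xi_V,\xi_{V'}\rangle^l. \]
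Each term is positive definite by Schur's product theorem.
\end{proof}

\subsection{Fourth moments}
Let $x=\sum_ga_g\otimes\lambda(g)$ be a finite sum with matrix coefficients, and put $X_{uv}=a_{u^{-1}v}$. For a function $k(u,u',v,v')$ on $\Gamma^4$ that is invariant under simultaneous left translation, define
\[ \Lambda_x(k)=\sum_{(u,u',v,v')\in\Gamma\backslash\Gamma^4}k(u,u',v,v')\,\Tr\big(X_{uv}X_{u'v}^*X_{u'v'}X_{uv'}^*\big). \]
The sum is finite, and $\Lambda_x(1)=(\Tr\otimes\tau)(xx^*xx^*)=\|x\|_4^4$. We write $k\succeq0$ if $\Lambda_x(k)\geq0$ for all such $x$. This condition is stable under sums and positive multiples.

\begin{lemma}\label{lem=reflection}
Suppose that $k$ is positive definite in $(v,v')$ for every fixed $(u,u')$, or positive definite in $(u,u')$ for every fixed $(v,v')$. Then $k\succeq0$.
\end{lemma}
\begin{proof}
In the first case, represent the orbits by the quadruples with $u=1$, and fix $u'$. The trace equals $\Tr(Z_vZ_{v'}^*)$ with $Z_v=X_{uv}X_{u'v}^*$, so the sum over $v$ and $v'$ is nonnegative. In the second case, take $v=1$ and fix $v'$. The trace then equals $\Tr(W_uW_{u'}^*)$ with $W_u=X_{uv'}^*X_{uv}$.
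\end{proof}

Consider the two functions
\begin{align*}
P&=\psi(u^{-1}v)+\psi(u'^{-1}v)+\psi(u'^{-1}v')+\psi(u^{-1}v'),\\
F&=\psi(u^{-1}v)-\psi(u'^{-1}v)+\psi(u'^{-1}v')-\psi(u^{-1}v').
\end{align*}

\begin{prop}\label{prop=perimeter}
We have $3P\pm iF\succeq0$.
\end{prop}
\begin{proof}
Write $G_a=G_{a,a}$, and put
\begin{gather*}
S=[u,u',v]+[u,u',v'],\qquad S'=[u,v,v']+[u',v,v'],\\
H=G_u(v,v')+G_{u'}(v,v'),\qquad \rho(a,b)=[a,a,b]+[a,b,b]\geq0.
\end{gather*}
By the definitions, $P=H+S'$. By Lemmas \ref{lem=lorentz} and \ref{lem=reflection}, we have $H\succeq0$, and also
\begin{align*}
2S-S'-\rho(u,u')&=G_{u,u'}(v,v')+G_{u',u}(v,v')\succeq0,\\
2S'-S-\rho(v,v')&=G_{v,v'}(u,u')+G_{v',v}(u,u')\succeq0.
\end{align*}
Moreover, $\rho(v,v')\succeq0$, since it is a nonnegative constant as a kernel in $(u,u')$. Adding the first line, twice the second line and $2\rho(v,v')$ eliminates $S$ and gives
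\begin{equation}\label{eq=S}
3S'-\rho(u,u')\succeq0.
\end{equation}

Next we deal with $F$. Let $G$ be a real positive definite kernel, say $G(v,v')=\langle\Phi(v),\Phi(v')\rangle$, and let $w$ be any point. Then
\[ G^{w,\pm}(v,v')=G(v,v')+G(w,w)\pm i\big(G(v,w)-G(v',w)\big) \]
is positive definite, because it is the Gram kernel of the vectors $\Phi(v)\mp i\Phi(w)$. From the definition of $G_a$, we find
\begin{gather*}
G_u(u',u')+G_{u'}(u,u)=\rho(u,u'),\\
\big(G_u(v,u')-G_u(v',u')\big)-\big(G_{u'}(v,u)-G_{u'}(v',u)\big)=F.
\end{gather*}
Therefore, by Lemma \ref{lem=reflection},
\begin{equation}\label{eq=F}
H+\rho(u,u')\pm iF=G_u^{u',\pm}(v,v')+G_{u'}^{u,\mp}(v,v')\succeq0.
\end{equation}
Since $P=H+S'$, the function $3P\pm iF$ is the sum of $2H$ and the left-hand sides of \eqref{eq=S} and \eqref{eq=F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=contraction}]
Let $|\theta|\leq\frac13$. The function $P+i\theta F$ is a convex combination of $P+\frac i3F$ and $P-\frac i3F$, so $P+i\theta F\succeq0$. For $x$ as above and $t\geq0$, put $x_t=(\mathrm{id}\otimes T_{t(1+i\theta)})x$. Then $\|x_t\|_4^4=\Lambda_x(e^{-t(P+i\theta F)})$, and hence
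\[ \frac{d}{dt}\|x_t\|_4^4=-\Lambda_{x_t}(P+i\theta F)\leq0. \]
This proves the theorem for $p=4$. The adjoint of $\mathrm{id}\otimes T_z$ for the pairing $(\Tr\otimes\tau)(xy^*)$ is $\mathrm{id}\otimes T_{\bar z}$, which gives the case $p=\frac43$. The other values of $p$ follow by complex interpolation.
\end{proof}

\subsection{Finite-rank approximation}
To reach maps of finite rank, we use analytic continuation, as De Canni\`ere and Haagerup did for the groups $\mathrm{SO}_0(n,1)$ \cite{dCH}.

\begin{proof}[Proof of Theorem \ref{thm=CCAP}]
Let $\mathcal B$ be the Banach space of completely bounded maps on $L^p(L(\Gamma))$, and let $\mathcal F\subset\mathcal B$ be the norm closure of the finite-rank maps. Let $\Sigma=\{z:|\operatorname{Im}z|<\frac13\operatorname{Re}z\}$. By Theorem \ref{thm=contraction}, the map $z\mapsto T_z$ from $\Sigma$ to $\mathcal B$ is bounded. For finite sums $x,y$ with matrix coefficients, $z\mapsto(\Tr\otimes\tau)((\mathrm{id}\otimes T_z)(x)y^*)$ is holomorphic. These functionals are norming for $\mathcal B$, so $z\mapsto T_z$ is holomorphic in norm.

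Since $\Gamma$ is discrete, comparison with the Haar measure shows that the number of $g\in\Gamma$ with $\psi(g)\leq R$ grows at most exponentially in $R$. So $e^{-z\psi}\in\ell^1(\Gamma)$ if $\operatorname{Re}z$ is large. For such $z$, the series $T_z=\sum_ge^{-z\psi(g)}\theta_g\otimes\lambda(g)$ of rank one maps converges absolutely in $\mathcal B$, and $T_z\in\mathcal F$. The image of $T_z$ in $\mathcal B/\mathcal F$ is thus a holomorphic function on $\Sigma$ that vanishes on a nonempty open set. Hence $T_z\in\mathcal F$ for all $z\in\Sigma$.

Choose finite-rank maps $U_l$ with $\|U_l-T_{1/l}\|_{cb}\leq1/l$. The maps $\frac{l}{l+1}U_l$ are complete contractions. They converge to the identity on each $\lambda(g)$, and therefore pointwise on $L^p(L(\Gamma))$. This proves the CCAP. The last assertion of the theorem follows by combining this with Theorem \ref{thm=noAP} for $n=3$.
\end{proof}

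\begin{proof}[Proof of Corollary \ref{cor=noniso}]
Let $\mathcal M=M_k(\C)\otimes L(\SL(3,\Z))$ and $\mathcal N=L(\PSL(n,\Z))$. The space $L^4(\mathcal M)$ is isomorphic to a finite direct sum of copies of $L^4(L(\SL(3,\Z)))$, so it has the AP by Theorem \ref{thm=CCAP}. The groups $\PSL(n,\Z)$ and $\SL(n,\Z)$ are commensurable, and $4>2+\frac{2}{n-2}$ because $n\geq4$. By Theorem \ref{thm=noAP} and Section \ref{subsec=AP}, $L^4(\mathcal N)$ fails the AP.

Suppose that $\mathcal N$ is a von Neumann subalgebra of $\mathcal M$, with unit $e$. As $\mathcal N$ is a factor, the trace of $\mathcal M$ restricts to a multiple of its canonical trace. The map $x\mapsto exe$, followed by the trace-preserving conditional expectation from $e\mathcal Me$ onto $\mathcal N$, is then a bounded projection from $L^4(\mathcal M)$ onto $L^4(\mathcal N)$. This is a contradiction, since the AP passes to complemented subspaces.
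\end{proof}

\end{document}
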